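# The maximal initial dissipation rate of a vortex sheet

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $v_0$ be a bounded BV velocity field on $\mathbb R^d$, $d\ge2$, with compactly supported vorticity, and let $\kappa=\frac1{48}\int_J|v_0^+-v_0^-|^3\,d\mathcal H^{d-1}$, where $J$ is its jump set. We prove that no weak Euler solution has initial energy dissipation rate greater than $\kappa$. If $\kappa>0$, this rate is attained by infinitely many solutions satisfying the local energy inequality. We also extend the theorem of Mengual and Székelyhidi, with bounded solutions and a linearly growing turbulent zone, from $C^{5,\alpha}$ curves to $C^{1,\alpha}$ hypersurfaces.

## 1. Introduction

We study the Euler equations
$$\partial_tv+\operatorname{div}(v\otimes v)+\nabla p=0,\qquad \operatorname{div}v=0,\qquad v(0)=v_0 .$$

### Previous results

Székelyhidi [Sz] constructed infinitely many admissible solutions from the flat vortex sheet. Mengual and Székelyhidi [MS] treated closed planar $C^{5,\alpha}$ curves with strength $0\not\equiv\varpi_0\in C^{4,\alpha}$. Their solutions are bounded, are smooth outside a zone of width $O(t)$, and satisfy the global energy inequality. Their initial dissipation rates approach $\frac1{48}\int|\varpi_0|^3$, and they ask whether their rates are optimal.

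For flat sheets, Gebhard and Kolumbán [GK] obtained the local energy inequality in two dimensions. Enciso, Peñafiel-Tomás and Peralta-Salas [EPP] obtained three-dimensional solutions that are Hölder continuous for $t>0$. Upper bounds for flat viscous mixing layers appear in [KMW].

Two recent papers treat very general data. By [GE], every divergence-free $L^2$ datum on the torus has a global weak solution whose energy never exceeds its initial value. Li [Li] constructs global planar solutions with integrable vorticity from every compactly supported vorticity measure in $H^{-1}$. Neither statement gives a dissipation rate or the local energy inequality.

### New results

Throughout, $d\ge2$ and $v_0\in L^\infty\cap BV_{\rm loc}(\mathbb R^d;\mathbb R^d)$ is divergence free, tends to zero at infinity, and has compact vorticity support $\Sigma=\operatorname{supp}\operatorname{curl}v_0$. On the jump set $J\subset\Sigma$, with normal $\nu$ and traces $v_0^\pm$, put $j=v_0^+-v_0^-$ and $a=\frac12(v_0^++v_0^-)$. Then $j\cdot\nu=0$. Define
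$$\mu=\tfrac1{48}|j|^3\,\mathcal H^{d-1}|_J,\qquad \kappa=\mu(\mathbb R^d)<\infty .$$
The set $J$ is only countably rectifiable, and the vorticity may also have absolutely continuous and Cantor parts.

A *weak solution* on $[0,T]$ is a distributional solution such that $v-v_0$ is weakly continuous in $L^2$ and vanishes at $t=0$. The energy may be infinite when $d=2$, so we use its increment
$$\mathcal E_v(t)=\lim_{r\to\infty}\frac12\int\chi(x/r)\big(|v(t)|^2-|v_0|^2\big)\,dx .$$
Here $\chi$ is a radial cutoff equal to $1$ near $0$. The limit exists by Lemma 1.

**Theorem A (upper bound).** Every weak solution satisfies
$$\liminf_{t\downarrow0}\frac{-\mathcal E_v(t)}{t}\le\kappa .$$
More precisely, if $\mathcal E_v\le0$ on $[0,T]$, then
$$\limsup_{\tau\downarrow0}\frac1{|\log\tau|}\int_\tau^T\frac{-\mathcal E_v(t)}t\,\frac{dt}t\le\kappa .$$

**Theorem B (attainment and local energy inequality).** Let $\kappa>0$, and let $\Omega\supset\Sigma$ be bounded, open and connected. There are $T>0$ and infinitely many weak solutions on $[0,T]$ with the following properties.

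1. $v-v_0\in C([0,T);L^2)$, and $v\in L^3$, $p\in L^{3/2}$ on $(0,T)\times\mathbb R^d$. Both $v$ and $p$ are bounded for $t\ge t_0$, for every $t_0>0$. Outside $\overline\Omega$ the solution is classical and irrotational.
2. $\mathcal E_v\in C^1([0,T))$, $\mathcal E_v'<0$, and $\mathcal E_v'(0)=-\kappa$.
3. With $\rho_t$ a standard mollifier of radius $t$,
$$\partial_t\tfrac{|v|^2}2+\operatorname{div}\Big(\big(\tfrac{|v|^2}2+p\big)v\Big)=-D,\qquad D(t)=\frac{|\mathcal E_v'(t)|}{\kappa}\,\rho_t*\mu\ge0. \tag{1}$$

If $d=2$, these solutions extend to all $t\ge0$ and still satisfy the local energy inequality.

**Theorem C (bounded solutions and a thin turbulent zone).** Suppose that $\kappa>0$, that $\Sigma$ lies in the boundary $\Gamma$ of a bounded $C^{1,\alpha}$ domain, and that $v_0$ is $C^\alpha$ up to $\Gamma$ from either side, where $0<\alpha<1$. For every $\kappa'\in[0,\kappa)$ there are $T,C>0$ and infinitely many weak solutions such that:

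- $v,p\in L^\infty((0,T)\times\mathbb R^d)$;
- $\mathcal E_v(t)=-\kappa't$;
- the solution is classical and irrotational where $\operatorname{dist}(x,\Gamma)>Ct$.

By the Plemelj–Privalov theorem, Theorem C applies to a regular simple closed $C^{1,\alpha}$ curve with strength $0\not\equiv\varpi_0\in C^\alpha$. In that case $|j|=|\varpi_0|$, and $v_0\in BV_{\rm loc}$ because $|\nabla v_0|\le C\operatorname{dist}(\cdot,\Gamma)^{\alpha-1}$. Thus [MS, Theorem 1.1] holds with four fewer derivatives, and in every dimension.

Theorems A and B answer the optimality question of [MS] for the total initial rate. To my knowledge, Theorem B is also the first construction of dissipating solutions with the local energy inequality for general curved sheets.

The solutions of Theorem B are not claimed to stay bounded as $t\downarrow0$. Those of Theorem C are not claimed to satisfy the local energy inequality.

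The optimal flat profile is that of [Sz]. The test field for Theorem A is in the spirit of Brenier's duality [Br]. Section 5 follows De Lellis and Székelyhidi [DS], and takes from [GK] the idea of treating the energy flux as an unknown.

## 2. Preliminaries

We write $M=\|v_0\|_\infty$ and $(\nabla v)_{ik}=\partial_kv_i$. Norms $\|\cdot\|_q$ are spatial. The Leray projector is $\mathbb P$, and $\mathbb Q=\mathrm{Id}-\mathbb P$. The mollifier $\rho$ is radial and is positive exactly on the open unit ball.

The notation $f\equiv g$ means that $f-g$ is a gradient. The notation $f=\mathcal O(t^s)$ means $|\nabla^k_{t,x}f|\le C_kt^{s-k}$ for all $k\ge0$. The tensor
$$f\odot g=f\otimes g+g\otimes f-(f\cdot g)\mathrm{Id}$$
is divergence free wherever $f$ and $g$ are both divergence free and curl free.

Outside $\Sigma$ the field $v_0$ is harmonic, so $\rho_\ell*v_0=v_0$ at distance greater than $\ell$ from $\Sigma$. The Biot–Savart law gives $|\nabla^kv_0|\le C_k|x|^{1-d-k}$ for large $x$.

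A *Reynolds pair* $(v,R)$ consists of a divergence-free $v$, with the time continuity and initial value required of a weak solution, and a symmetric $R\in L^\infty_tL^1_x$, such that $\partial_tv+\operatorname{div}(v\otimes v+R)\equiv0$.

**Lemma 1 (relative energy).** For a Reynolds pair, $\mathcal E_v$ exists. Let $\Phi$ be smooth and divergence free for $t>0$, with $\Phi-v_0\in C([0,T];L^2)$. Suppose $\|\Phi\|_{W^{1,\infty}}+\|\nabla_{t,x}\Phi\|_2$ is locally bounded on $(0,T]$. Put $u=v-\Phi$ and $I=\mathcal E_v-\frac12\|u\|_2^2$. Then $I$ is continuous on $[0,T]$, is locally Lipschitz on $(0,T]$, and
$$I'=\int u\cdot(\partial_t\Phi+\Phi\cdot\nabla\Phi)+(u\otimes u+R):\nabla\Phi. \tag{2}$$

*Proof.* Choose a smooth $\sigma$ with $v_0-\sigma\in L^2$. For $d\ge3$ take $\sigma=0$. For $d=2$ take $\sigma=f(|x|)x^\perp$, equal to a multiple of $x^\perp/|x|^2$ for large $x$. Testing the equation with the divergence-free field $\chi(x/r)\sigma$ gives
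$$\lim_{r\to\infty}\int\chi(x/r)\,\sigma\cdot(v(t)-v_0)=\int_0^t\!\!\int(v\otimes v+R):\nabla\sigma=:Y(t).$$
Hence $\mathcal E_v=\frac12\|v-\sigma\|_2^2-\frac12\|v_0-\sigma\|_2^2+Y$, and
$$I=\langle v-\sigma,\Phi-\sigma\rangle-\tfrac12\|\Phi-\sigma\|_2^2-\tfrac12\|v_0-\sigma\|_2^2+Y .$$
Since $v\otimes v+R\in L^1+L^2$, approximation allows us to test with $\Phi-\sigma$. This gives $I'=\int u\cdot\partial_t\Phi+(v\otimes v+R):\nabla\Phi$. Formula (2) follows because $\int v\cdot\nabla|\Phi|^2=0$. ∎

The next lemma says that quadratic increments see only jumps; compare [Po].

**Lemma 2.** Let $f\in L^\infty\cap BV_{\rm loc}$ equal $v_0$ outside a compact set, and put $f_\ell=\rho_\ell*f$. Then
$$\limsup_{\ell\to0}\Big(\ell^{-1}\|f_\ell-f\|_2^2+\ell\|\nabla_{\ell,x}f_\ell\|_2^2\Big)\le C\int_{J_f}|f^+-f^-|^2\,d\mathcal H^{d-1}.$$

*Proof.* The bracket is at most $C\ell^{-1}\int_{B_1}\|f(\cdot+\ell z)-f\|_2^2\,dz$. After subtracting a smooth field with gradient in $L^2$, we may assume that $f$ has compact support. For a BV function $g$ on the line,
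$$\frac1h\int|g(s+h)-g(s)|^2ds\le\min\Big\{2\|g\|_\infty|Dg|(\mathbb R),\ (|Dg|\otimes|Dg|)\{|s-s'|\le h\}\Big\}.$$
As $h\to0$, the second entry tends to the sum of the squared jumps of $g$. Apply this on lines parallel to $z$. The slicing theorems [AFP, §3.11] and the reverse Fatou lemma give the result. ∎

On a bounded connected smooth domain, the Bogovskii operator $\mathcal B$ solves $\operatorname{div}\mathcal Bf=f$ for mean-zero $f$. It is bounded from $L^q$ to $W_0^{1,q}$ and from $W^{1,q}_0$ to $W_0^{2,q}$, for $1<q<\infty$. Its kernel is $O(|x-y|^{1-d})$, so it is also bounded on $L^1$ [Ga, §III.3]. We need a known symmetric version; compare [IO].

**Lemma 3.** On such a domain there is a linear operator $\mathcal S$, bounded from $L^q$ to $W_0^{1,q}$, such that $\mathcal Sf$ is symmetric and $\operatorname{div}\mathcal Sf=f$ whenever $f$ is orthogonal to all infinitesimal rigid motions.

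*Proof.* Let $A=\mathcal Bf$, row by row. Its antisymmetric part has mean zero. Applying $\mathcal B$ again writes that part as $\partial_lC_{ikl}$, with $C_{ikl}=-C_{kil}$. Set
$$(\mathcal Sf)_{ik}=\tfrac12(A_{ik}+A_{ki})+\partial_l(C_{ilk}+C_{kli}).\qquad∎$$

## 3. Opening the jump set into a layer

A *profile* is an even, nonnegative $\psi\in C_c^\infty(\mathbb R)$ with $\int\psi=1$. Put $\Psi(\xi)=\int_0^\xi\psi$. For a flat sheet, the field we want is
$$a+j\Psi(\xi),\qquad \xi=\frac{x\cdot\nu-t\,a\cdot\nu}{|j|\,t}.$$
The next proposition transfers it to a general jump set. It serves both for the upper bound and for the construction.

**Proposition 4.** Fix a profile $\psi$ and a bounded open set $\Omega_1\supset\Sigma$. For each $\varepsilon\in(0,1)$ there are a smooth divergence-free field $V$, defined for small $t>0$, and finitely many

- cutoffs $\chi_k\in C_c^\infty(\Omega_1;[0,1])$ with disjoint supports,
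- numbers $c_k\in(0,2M]$ and orthonormal pairs $\tau_k,\nu_k$,
- smooth functions $\xi_k(t,x)$,

such that the following hold for all small $t$.

**(a)** $V=v_0$ outside $\Omega_1$, $V=\mathcal O(1)$, $|V|\le C$, and $\|V-v_0\|_2+t\|\nabla_{t,x}V\|_2\le C\sqrt t$.

**(b)** The field $t\nabla V-\sum\chi_k\psi(\xi_k)\,\tau_k\otimes\nu_k$ has $L^\infty$ norm at most $\varepsilon$ and $L^2$ norm at most $\varepsilon\sqrt t$.

**(c)** $\big\|t(\partial_tV+V\cdot\nabla V)+\sum c_k\chi_k\xi_k\psi(\xi_k)\tau_k\big\|_2\le\varepsilon\sqrt t$.

Moreover, for $f\in C_c^\infty(\mathbb R)$, $i\in\{1,2\}$ and small $t$:

**(d)** The functions $\chi_kf(\xi_k)$ are $\mathcal O(1)$, their supports have total measure at most $C_ft$, and
$$\big|t\nabla\big(c_k\chi_k^if(\xi_k)\big)-\chi_k^if'(\xi_k)\nu_k\big|\le C_f\varepsilon .$$

**(e)** $\big|\sum\int c_k^2\chi_k^if(\xi_k)\,dx-48\kappa t\int f\big|\le C_f\varepsilon t$.

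The constant $C$ depends only on $v_0$ and on bounds for $\|\psi\|_\infty$ and $\operatorname{supp}\psi$. The constant $C_f$ is independent of $\varepsilon$. The constants in $\mathcal O(1)$ may depend on $\varepsilon$.

*Proof.* We choose $K$ large, then $\delta$ small, then $t$ small. Write $o_\delta$ for a quantity that tends to zero when first $t\to0$ and then $\delta\to0$, with $K$ fixed. Call a field *negligible* if its squared $L^2$ norm is at most $(C/K+o_\delta)t$.

*Patches.* The set $J'=\{|j|>K^{-2}\}$ is rectifiable and has finite $\mathcal H^{d-1}$ measure. By rectifiability and Lusin's theorem, all of $J'$ except a set of measure $\delta$ is covered by finitely many disjoint compact sets $C_k\subset J'$ with two properties.

- $C_k\subset\Gamma_k=\{\phi_k=0\}$, where $\phi_k(x)-x\cdot\nu_k$ is $\delta$-Lipschitz and is constant in the direction of the unit vector $\nu_k$.
- On $C_k$, the traces of $v_0$ from $\{\pm\phi_k>0\}$ are within $\delta$ of $a_k\pm j_k/2$. Here $(a_k,j_k,\nu_k)$ is the value of $(a,j,\nu)$ at a point of $C_k$, and $j_k\perp\nu_k$.

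Put $c_k=|j_k|$, $\tau_k=j_k/c_k$ and $b_k=a_k\cdot\nu_k$. Take $\chi_k=1$ near $C_k$, with support so small that $\Gamma_k'=\Gamma_k\cap\operatorname{supp}\chi_k$ satisfies $\sum\mathcal H^{d-1}(\Gamma_k'\setminus C_k)\le\delta$. Then
$$\sum c_k^n\,\mathcal H^{d-1}(\Gamma_k')=\int_{J'}|j|^n\,d\mathcal H^{d-1}+o_\delta,\qquad n=1,2,3. \tag{3}$$

Set $y_k=t^{-1}\rho_t*\phi_k$ and $\xi_k=(y_k-b_k)/c_k$. Then $t\,\nu_k\cdot\nabla y_k=1$, and
$$|y_k-\phi_k/t|+|t\nabla y_k-\nu_k|+|t\partial_ty_k+y_k|+t|\nabla_{t,x}(t\nabla y_k)|\le C\delta. \tag{4}$$
Integrating along $\nu_k$, we have $dx=c_kt\,d\xi_k\,dx'$ with $x'\in\nu_k^\perp$. Thus (3) and (4) give (d) and (e). They also show that the slabs
$$Z_k=\{|y_k|\le2K,\ \operatorname{dist}(x,\operatorname{supp}\chi_k)\le Kt\},$$
which are disjoint for small $t$, satisfy
$$\sum|Z_k|\le C_Kt,\qquad \sum c_k^2|Z_k|\le CKt. \tag{5}$$

*The field.* Define the odd function $H$ by $H(x_1)=\rho_K*(\frac12\operatorname{sgn}x_1)$. Then $|H''|\le CK^{-2}$. Put
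$$h_k(y)=\int_{-\infty}^{y-b_k}\big(\Psi(s/c_k)-H(s)\big)\,ds .$$
The integrand is odd and compactly supported, so $h_k$ is supported in $(-2K,2K)$ when $K$ is large. Define
$$V=\rho_{Kt}*v_0+\sum G_k,\qquad G_k=\operatorname{div}\big[t\chi_kh_k(y_k)(j_k\otimes\nu_k-\nu_k\otimes j_k)\big].$$
This field is divergence free, equals $v_0$ outside $\Omega_1$, and is $\mathcal O(1)$. We now drop the index $k$. By (4), uniformly on $Z$,
$$G=\chi h'(y)j+o_\delta,\qquad t\nabla G=\chi h''(y)\,j\otimes\nu+o_\delta,\qquad t\partial_tG=-\chi yh''(y)j+o_\delta .$$
Since $|h'|\le1$, we have $|V|\le C$.

*The mollified datum.* Write $v_0=r+\sum\frac12\chi_kj_k\operatorname{sgn}\phi_k$. The choice of patches gives
$$\int_{J_r}|r^+-r^-|^2\le K^{-2}\int_J|j|+o_\delta .$$
By Lemma 2, $t\nabla_{t,x}(\rho_{Kt}*r)$ is negligible. Also $|t\nabla(\rho_{Kt}*r)|\le C/K$.

Next consider $s=\rho_{Kt}*(\frac12\chi\operatorname{sgn}\phi)$, which has bounded support. For $x\notin Z$, either $\chi$ vanishes on $B_{Kt}(x)$ or $\operatorname{sgn}\phi$ is constant there. Hence $t\nabla_{t,x}s=O(t)$ outside $Z$.

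For $x\in Z$, freeze $\chi$ in the convolution and replace $\phi(x-z)$ by $ty(x)-z\cdot\nu$. This changes the sign on a fraction $O(\delta)$ of the ball. Therefore
$$t\nabla s=\chi H'(y)\nu+o_\delta,\qquad t\partial_ts=-\chi yH'(y)+o_\delta .$$

*Conclusion.* We have
$$(h''+H')(y)\,j=\psi(\xi)\tau+\big(H'(y)-H'(y-b)\big)j .$$
On $Z$ the last term is $O(c/K)$, even after multiplication by $y$. It is therefore negligible by (5). This proves (b), and shows that $t\partial_tV+\sum\chi_ky_k\psi(\xi_k)\tau_k$ is negligible.

On $Z_k$ we have $V\cdot\nu_k-b_k=\rho_{Kt}*(v_0\cdot\nu_k-b_k)+o_\delta$. Along almost every line parallel to $\nu_k$, the field $v_0$ converges to its one-sided traces on $\Gamma_k$. Jensen's inequality and bounded convergence give
$$\frac1t\sum\int_{Z_k}|V\cdot\nu_k-b_k|^2\le CK\sum_{k,\pm}\int_{\Gamma_k'}|v_0^\pm\cdot\nu_k-b_k|^2+o_\delta=o_\delta .$$
With (b), this shows that $tV\cdot\nabla V-\sum\chi_kb_k\psi(\xi_k)\tau_k$ is negligible. Since $y_k-b_k=c_k\xi_k$, we obtain (c).

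These formulas and (d) give $\|\nabla_{t,x}V\|_2\le Ct^{-1/2}$. Since $V(t)\to v_0$ in $L^2$, integration in time completes (a). ∎

## 4. Proof of Theorem A

If the first assertion fails, then $\mathcal E_v\le0$ near $t=0$ and the second assertion fails on that interval. So we assume $\mathcal E_v\le0$ and prove the second.

**A rough bound.** Apply Lemma 1 on $[0,\tau]$ with $\Phi=\rho_\tau*v_0$. The function $Y=-I$ dominates both $\frac12\|v-\Phi\|_2^2$ and $|\mathcal E_v|$. By Lemma 2,
$$Y(0)\le C\tau,\qquad Y'\le C\sqrt{Y/\tau}+CY/\tau .$$
Gronwall's inequality gives $Y(\tau)\le C\tau$. Hence, for small $t$,
$$\|v(t)-v_0\|_2^2+|\mathcal E_v(t)|\le Ct. \tag{6}$$

**The sharp bound.** Fix a profile $\psi\le1$, and apply Lemma 1 with $\Phi=V$ from Proposition 4. By (6) and (a), $\|u\|_2^2+|I|\le Ct$ with $C$ independent of $\varepsilon$. Define
$$A=\mathrm{Id}+\sum\chi_k\psi(\xi_k)(\tau_k\otimes\nu_k+\nu_k\otimes\tau_k),\qquad u_*=\sum c_k\chi_k\xi_k\psi(\xi_k)\tau_k .$$
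Then $A\ge0$ because $\psi\le1$, and $u_*\cdot Au_*=|u_*|^2$. By (2), (b) and (c),
$$tI'+\tfrac12\|u\|_2^2\ge\int\big(\tfrac12u\cdot Au-u\cdot u_*\big)-C\varepsilon t .$$

The function $f(\xi)=\int_{-\infty}^\xi s\psi(s)^2ds$ has compact support. By (d), the field
$$Au_*-u_*=\sum c_k\chi_k^2f'(\xi_k)\nu_k$$
is within $C\varepsilon\sqrt t$ in $L^2$ of the gradient $t\nabla\sum c_k^2\chi_k^2f(\xi_k)$. Since $\operatorname{div}u=0$, we may replace $u\cdot u_*$ by $u\cdot Au_*$ at the cost $C\varepsilon t$. Completing the square and using (e), we get
$$tI'+\tfrac12\|u\|_2^2\ge-\tfrac12\|u_*\|_2^2-C\varepsilon t\ge-\Big(24\kappa\int\xi^2\psi^2+C\varepsilon\Big)t .$$
As $\frac12\|u\|_2^2=\mathcal E_v-I$, this says that for almost every small $t$,
$$\frac{-\mathcal E_v}{t}\le24\kappa\int\xi^2\psi^2+C\varepsilon+t\Big(\frac It\Big)' .$$
Integrate against $dt/t$. The last term contributes a bounded amount, since $I/t$ is bounded. Letting $\varepsilon\to0$, we find that the upper limit in Theorem A is at most $24\kappa\int\xi^2\psi^2$.

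Finally, the function $\psi_*(\xi)=\min\{1,1/(16\xi^2)\}$ satisfies
$$\int\psi_*=1,\qquad \int\xi^2\psi_*^2=\frac1{96}+\frac1{32}=\frac1{24}.$$
Truncating, mollifying and slightly dilating $\psi_*$ gives profiles $\psi\le1$ with $\int\xi^2\psi^2\to1/24$. ∎

## 5. Convex integration with the energy flux

Let $\mathcal U\subset(0,T)\times\mathbb R^d$ be bounded and open, with time slices $\Omega_t$ whose measure is positive and continuous in $t$. Let $(\bar v,\bar R)$ be a Reynolds pair with pressure $p$. Assume that $\bar v-v_0\in C([0,T];L^2)$ and that $\bar R=0$ outside $\mathcal U$. Put $U=\bar v\otimes\bar v+\bar R$.

**Proposition 5.**

**(i)** Suppose $\bar v$ and $\bar R$ are bounded and continuous on $\mathcal U$, with $\bar R>0$. Then there are infinitely many weak solutions $v$ with pressure $p$ that are bounded on $\mathcal U$ and equal $\bar v$ outside $\mathcal U$, including at $t=T$. They satisfy $v-v_0\in C((0,T);L^2)$ and
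$$\mathcal E_v(t)=\mathcal E_{\bar v}(t)+\tfrac12\int\operatorname{tr}\bar R(t),\qquad 0<t<T .$$

**(ii)** Suppose instead that $\Omega_t=\Omega$ and
$$\partial_t\tfrac12\operatorname{tr}U+\operatorname{div}m=-D,\qquad m=(\tfrac12|\bar v|^2+p)\bar v\ \text{ outside }\mathcal U .$$
Suppose that $\bar v,\bar R,p,m$ extend continuously from $\mathcal U$ to $(0,T]\times\overline\Omega$, with $\bar R>0$ there. Suppose also that $U,p\in L^{3/2}(\mathcal U)$ and $m\in L^1(\mathcal U)$. Then the conclusion of (i) holds, except that $v$ is bounded on $\mathcal U$ only away from $t=0$. In addition, $v\in L^3(\mathcal U)$ and the local energy balance in (1) holds with this $D$.

*Proof.* We prove (ii) and indicate the change for (i) at the end. Consider states $z=(v,U,m,s)$ with $U$ symmetric and $s$ scalar. Define
$$Z(a)=\big(a,\ a\otimes a,\ (\tfrac12|a|^2+p)a,\ |a|^3\big),\qquad \mathcal K_{p,r}=\operatorname{conv}\{Z(a):|a|\le r\}.$$
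The set $\mathcal K_{p,r}$ is the image of $\mathcal K_{0,1}$ under a linear isomorphism depending continuously on $(p,r)$. Hence the condition $z\in\operatorname{int}\mathcal K_{p,r}$ is open in $(z,p,r)$.

*The hull.* Suppose $U-v\otimes v>0$, with eigenvalues $\lambda_i$ and unit eigenvectors $e_i$. The average of $Z$ over the $2d$ points $v\pm\sqrt{d\lambda_i}\,e_i$ is a state $(v,U,m^0,s^0)$ with $|m^0-pv|+s^0\le C|U|^{3/2}$. Also $L^{-3}Z(Le)\to(0,0,e/2,1)$ as $L\to\infty$, for every unit vector $e$. Thus the open set
$$\{U>v\otimes v,\quad s>C|U|^{3/2}+2|m-pv|\}$$
lies in the closure of $\operatorname{conv}Z(\mathbb R^d)$. By convexity it lies in the interior of $\operatorname{conv}Z(\mathbb R^d)$.

Complete the given fields to a state $z_0$ by setting $s=1+C|U|^{3/2}+2|m-p\bar v|\in L^1(\mathcal U)$. Each interior point is interior to a simplex in the hull. By compactness there is a continuous $r$ on $(0,T]$ such that
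$$z_0(t,x)\in\operatorname{int}\mathcal K_{p(t,x),r(t)}\quad\text{on }\mathcal U .$$
Call a continuous state with this property *strict*.

*Segments.* Put $\Delta(z)=\operatorname{tr}U-|v|^2$. By Carathéodory's theorem, an interior point of $\mathcal K_{p,r}$ is a convex combination $\sum\lambda_iZ(a_i)$ with a bounded number of terms. Let $\lambda_0$ be the largest weight. Then
$$\Delta(z)=\sum\lambda_i|a_i-v|^2\le Cr\max_i\lambda_i|a_i-a_0| .$$
For a maximizing $i$, the points $z\pm\lambda_i(Z(a_i)-Z(a_0))$ lie in $\mathcal K_{p,r}$. Halving this segment, we find $a,b,\lambda$ with
$$z\pm\lambda(Z(a)-Z(b))\in\operatorname{int}\mathcal K_{p,r},\qquad \lambda|a-b|\ge c\,\Delta(z)/r. \tag{7}$$
Taylor's formula also gives $|z-Z(v)|\le C_r\Delta(z)$.

*Waves.* Freeze $p$. Let $n=a-b$ and $\bar a=(a+b)/2$. Choose a unit vector $\eta\perp n$ and put $\vartheta=\eta\cdot(x-t\bar a)$. For $\chi\in C_c^\infty(\mathcal U)$ define
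$$\varphi=-N^{-3}\operatorname{div}\big[\chi\sin(N\vartheta)(n\otimes\eta-\eta\otimes n)\big],\qquad \tilde v=\operatorname{div}\nabla\varphi,$$
$$\tilde U=\tilde v\otimes\bar a+\bar a\otimes\tilde v-(\partial_t+\bar a\cdot\nabla)(\nabla\varphi+\nabla\varphi^T),$$
$$\tilde m=\tilde U\bar a+\Big(p+\frac{|a|^2+|b|^2}4-|\bar a|^2\Big)\tilde v,\qquad \tilde s=\frac{|a|^3-|b|^3}{|n|^2}\,n\cdot\tilde v .$$
Since $\operatorname{div}\varphi=0$, we have $\frac12\operatorname{tr}\tilde U=\bar a\cdot\tilde v$ and
$$\operatorname{div}\tilde v=0,\quad \partial_t\tilde v+\operatorname{div}\tilde U=0,\quad \partial_t\tfrac12\operatorname{tr}\tilde U+\operatorname{div}\tilde m=0,\quad \int\tilde z\,dx=0. \tag{8}$$
Since $(\partial_t+\bar a\cdot\nabla)\vartheta=0$, we also have
$$\tilde z=\chi\cos(N\vartheta)\,(Z(a)-Z(b))+O(1/N).$$

*One step.* Let $z$ be strict and let $Q\subset\mathcal U$ be compact. A segment chosen by (7) at one point works in a neighbourhood, with $c$ halved. Take cutoffs $\chi_1,\chi_2,\dots$ on a fine grid subordinate to these neighbourhoods. Arrange that $\sum\chi_i\le1$, with equality on $Q$, and that at most $2^{d+1}$ overlap.

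Let $\tilde z$ be the sum of the corresponding waves, with the amplitudes $\lambda$ from (7) and with frequency $iN$ for the $i$-th wave. By convexity, $z+\tilde z$ is strict for large $N$. As $N\to\infty$, $\tilde v(t)\rightharpoonup0$ uniformly in $t$. The cross terms in $\|\tilde v(t)\|_2^2$ also vanish uniformly, because the spatial frequencies have different lengths. Hence, uniformly in $t$,
$$\|\tilde v(t)\|_2^2\ge c\,r(t)^{-2}\int_{Q_t}\Delta(z)^2dx-o(1).$$

*Iteration.* By Dini's theorem there are compact sets $Q_n\subset\mathcal U$ with $|\Omega_t\setminus(Q_n)_t|\to0$ locally uniformly on $(0,T)$. Define $z_{n+1}=z_n+\tilde z_n$ by the preceding step on $Q_n$. Make the error $o(1)$ at most $2^{-n}$, and require
$$|\langle\tilde v_n(t),v_k(t)\rangle|\le2^{-n}\qquad\text{for all }k\le n\text{ and all }t .$$
By (8),
$$\delta_n(t):=\int_{\Omega_t}\Delta(z_n)=\int_{\Omega_t}\big(\operatorname{tr}U-|v_n|^2\big),$$
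which is nonnegative and uniformly bounded. On a compact time interval, Cauchy–Schwarz gives $\delta_{n+1}\le\delta_n-c\delta_n^2+o(1)$ uniformly. So $\delta_n\to0$ locally uniformly. For $n>k$,
$$\|v_n-v_k\|_2^2\le\delta_k+2^{2-k}.$$
Thus $v_n-\bar v$ converges in $L^2$, locally uniformly in time, to some $v-\bar v$. Likewise $\|z_n-Z(v)\|_{L^1(\Omega_t)}\to0$.

Passing to the limit in (8) gives the Euler equations and the local energy balance. It also gives $\int_{\Omega_t}|v|^2=\int_{\Omega_t}\operatorname{tr}U$ and $\int_{\Omega_t}|v|^3=\int_{\Omega_t}s$.

Each $v_n-\bar v$ vanishes near $t=0$ and $t=T$, and $U_n-U$ is bounded in $L^\infty_tL^1_x$. Hence, for every test field $\Phi(x)$,
$$|\langle(v-\bar v)(t),\Phi\rangle|\le C\min(t,T-t)\|\nabla\Phi\|_\infty .$$
This proves weak continuity at both endpoints.

We can also keep $(v-\bar v)(T/2)$ in any prescribed weak neighbourhood of $0$. It is never $0$, since $\bar R>0$. So there are infinitely many solutions.

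For (i), omit the components $m$ and $s$. The points $v\pm\sqrt{d\lambda_i}\,e_i$ then show that $r$ can be taken constant. ∎

## 6. Proof of Theorem B

After shrinking $\Omega$, choose smooth connected domains $\Sigma\subset\Omega_1\Subset\Omega_2\Subset\Omega_3\Subset\Omega$. We decrease $T$ whenever necessary.

Let $\theta<1/4$ be a small dimensional constant, fixed in Step 2. Choose $K_0$ so large that
$$W=\rho_{K_0t}*v_0\qquad\text{satisfies}\qquad|\nabla W|\le\theta/t .$$
Put $D_W=\partial_t+W\cdot\nabla$. By Lemma 2, $\|W-v_0\|_2+t\|\nabla_{t,x}W\|_2\le C\sqrt t$.

### Step 1. An approximate Reynolds pair with the sharp rate

Consider smooth triples $(V,R,\pi)$ with $\operatorname{div}V=0$ and $R\ge0$, such that $u=V-W$, $R$ and $\pi$ vanish outside $\Omega_1$. Put $\Theta=u\otimes u+R$ and define
$$F=\partial_tV+\operatorname{div}(V\otimes V+R)+\nabla\pi=D_WW+D_Wu+u\cdot\nabla W+\operatorname{div}\Theta+\nabla\pi,$$
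$$\iota=\int u\cdot D_WW+\Theta:\nabla W,\qquad \mathcal F(t)=\tfrac12\int\operatorname{tr}\Theta+\int_0^t\iota .$$
Both $F$ and $\mathcal F$ are affine in $(u,\Theta,\pi)$. We claim that there is a triple with
$$|V|+|R|\le C,\quad \|\Theta\|_1\le Ct,\quad \|\nabla_{t,x}(V,R,\pi)\|_3\le Ct^{-3/4},\quad |\nabla F|\le Ct^{-3}, \tag{9}$$
$$\|F\|_2=o(t^{-1/2}),\qquad \mathcal F(t)=-\kappa t+o(t). \tag{10}$$

Take a profile $\psi\le2$ supported in $[-1,1]$, and take $V$ from Proposition 4. The function
$$\gamma(\xi)=\int_\xi^\infty s\psi(s)\,ds$$
is nonnegative and compactly supported. Set
$$R=\sum c_k^2\chi_k\gamma(\xi_k)\,(\tau_k-\nu_k)\otimes(\tau_k-\nu_k),\qquad \pi=-\sum c_k^2\chi_k\gamma(\xi_k).$$
By (d), $t(\operatorname{div}R+\nabla\pi)$ equals $\sum c_k\chi_k\xi_k\psi(\xi_k)\tau_k$ up to $O(\varepsilon\sqrt t)$ in $L^2$. So (c) gives $\|F\|_2=O(\varepsilon t^{-1/2})$.

Multiplying the definition of $F$ by $u$ and integrating gives
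$$\frac d{dt}\tfrac12\|u\|_2^2+\iota=\int R:\nabla V+u\cdot F .$$
Together with (b) and (e), this yields
$$\mathcal F(t)=48\kappa t\Big(\int\gamma-\int\gamma\psi\Big)+O(\varepsilon t).$$
As $\psi\to2\cdot\mathbf 1_{[-1/4,1/4]}$ in $L^1$, we have $\gamma\to(\frac1{16}-\xi^2)_+$ uniformly. Hence
$$\int\gamma\to\frac1{48},\qquad\int\gamma\psi\to\frac2{48}. \tag{11}$$

For each $n$ we therefore obtain a triple on an interval $(0,t_n]$ with
$$\|F_n\|_2\le t^{-1/2}/n,\qquad|\mathcal F_n+\kappa t|\le t/n .$$
The first two bounds in (9) hold uniformly in $n$. By (a) and (d), the last two quantities in (9) are at most $C_nt^{-2/3}$ and $C_nt^{-2}$. After decreasing $t_n$, all of (9) holds uniformly in $n$. In particular $|\iota_n|\le C$.

Choose a smooth partition of unity $\eta_n(t)$ on $(0,T]$, with $\eta_n$ compactly supported in $(0,t_n]$ and at most two nonzero at any time. Make the transitions over longer and longer intervals of $\log t$, so that $t\sum|\eta_n'(t)|\to0$ as $t\to0$. Set
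$$(u,\Theta,\pi)=\sum\eta_n\,(u_n,\Theta_n,\pi_n).$$
Then $R=\Theta-u\otimes u\ge0$ by convexity. The bounds (9) persist, since $\|(u_n,\Theta_n,\pi_n)\|_3\le Ct^{1/3}$. Finally,
$$F=\sum(\eta_nF_n+\eta_n'u_n),\qquad \mathcal F(t)-\sum\eta_n(t)\mathcal F_n(t)=\int_0^t\sum\big(\eta_n(s)-\eta_n(t)\big)\iota_n(s)\,ds .$$
The last integrand is $o(1)\log(t/s)$. This proves (10).

### Step 2. Removing the residual

We linearize around $W$, whose gradient is small enough to integrate from $t=0$. Put $F_0=F-\frac12\nabla|W|^2$. This field vanishes outside $\overline{\Omega_1}$ and satisfies $\|F_0\|_3\le Ct^{-3/4}$. We solve the linearized equation in the classical impulse form
$$D_Wh=-(\nabla W)^Th-(\nabla W-\nabla W^T)\,\mathbb Ph-F_0,\qquad h(0)=0 .$$
Integrate the right side along the measure-preserving flow of $W$. In the norm $\sup_tt^{-1/4}\|h(t)\|_3$, the resulting map has Lipschitz constant $C_d\theta$. We fix $\theta$ so that this is less than $1$. The map preserves the class of fields supported within distance $Mt$ of $\overline{\Omega_1}$.

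We obtain $h\in C([0,T];L^3)$, supported in a fixed compact subset of $\Omega_2$. Put $w=\mathbb Ph$. Then $\|w\|_2+\|w\|_3\le Ct^{1/4}$. Outside $\operatorname{supp}h$ the field $w$ is curl free, and $|\nabla^kw|\le C_k|x|^{-d-k}$ for large $x$.

The identity $D_W\nabla\varphi+(\nabla W)^T\nabla\varphi=\nabla D_W\varphi$, applied to $\nabla\varphi=\mathbb Qh$, gives
$$\partial_tw+\operatorname{div}(W\odot w)+F_0\equiv0. \tag{12}$$
Since $\operatorname{div}(W\cdot\nabla w)=\operatorname{div}(w\cdot\nabla W)$, applying $\mathbb P$ yields
$$D_Ww=(\mathbb Q-\mathbb P)(w\cdot\nabla W)-\mathbb PF .$$
The operator $\mathbb Q-\mathbb P$ is an isometry of $L^2$. Hence
$$\|w(t)\|_2\le Y(t):=\int_0^t\big(\theta\|w\|_2/s+\|F\|_2\big)\,ds .$$
We have $Y=O(t^{1/4})$ and $(t^{-\theta}Y)'\le t^{-\theta}\|F\|_2$. By (10),
$$\|w\|_2+t\|D_Ww\|_2=o(\sqrt t). \tag{13}$$

### Step 3. Smoothing and localizing

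Write $f^*=\rho_{t^5}*f$. Differentiating the kernel gives
$$|D_W(f^*)-(D_Wf)^*|(x)\le\frac Ct\,\frac1{|B_{t^5}|}\int_{B_{t^5}(x)}|f|. \tag{14}$$
Since $\operatorname{div}w=0$, we also have $\partial_t(w^*)=(\partial_tw)^*-\operatorname{div}N$, where
$$N=5t^4\int\rho(z)\big(w(x-t^5z)\otimes z+z\otimes w(x-t^5z)\big)\,dz .$$
Set $\bar v=V+w^*$. By (12),
$$\partial_t\bar v+\operatorname{div}(\bar v\otimes\bar v+R+S)\equiv F_0-F_0^*,\qquad S=(W\odot w)^*+N-V\odot w^*-\tfrac12w^*\odot w^* .$$

Put $\langle f\rangle=(|f|^2+t^2)^{1/2}$ and $\omega=\langle w\rangle^*$. Both $N$ and $(W\odot w)^*-W\odot w^*$ are bounded by $Ct^4\omega$. Therefore, by (9) and (13),
$$|S|\le C_0\,\omega(\langle u\rangle+\omega),\qquad \int_\Omega\omega(\langle u\rangle+\omega)=o(t). \tag{15}$$

Outside $\Omega_2$ we have $V=W=v_0$ and $w^*=w$, and these fields are curl free. Hence $\operatorname{div}S=0$ there. Moreover $S=O(|x|^{-d-1})$; for $N$ this uses $\int z\rho=0$.

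Take $\zeta\in C_c^\infty(\Omega_3;[0,1])$ equal to $1$ near $\overline{\Omega_2}$. The field $S\nabla\zeta=-\operatorname{div}((1-\zeta)S)$ is orthogonal to rigid motions, by symmetry and decay. So is $F_0^*-F_0$, since $\rho$ is even. Apply Lemma 3 on $\Omega_3$ and put
$$S'=\mathcal S(F_0^*-F_0-S\nabla\zeta),\qquad R_1=R+\zeta S+S' .$$
Then $(\bar v,R_1)$ is a Reynolds pair.

On $\operatorname{supp}\nabla\zeta$ we have $u=0$, and harmonicity gives $\omega\le C(\|w\|_2+t)$. Also $|F_0^*-F_0|\le Ct^2$ by (9). Taking $q>d$ in Lemma 3, we get
$$\|S'\|_\infty=o(t),\qquad \|R_1-R\|_1=o(t).$$

The pressure is $p_1=(-\Delta)^{-1}\operatorname{div}\operatorname{div}(\bar v\otimes\bar v+R_1)$. It is bounded in $L^{3/2}$ uniformly in $t$. It is continuous for $t>0$, and bounded for $t\ge t_0>0$, because its argument is continuous in time with values in $L^{3/2}\cap C^{1/2}$.

Lemma 1 with $\Phi=W$, together with (9), (10) and (13), now gives
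$$\mathcal E_{\bar v}+\tfrac12\int\operatorname{tr}R=\mathcal F+o(t)=-\kappa t+o(t). \tag{16}$$

### Step 4. Positivity and the energy flux

Define
$$\Lambda=dC_0\,\zeta\,\omega(\langle u\rangle+\omega),\qquad e_1=\tfrac12|\bar v|^2+\tfrac12\operatorname{tr}R+\Lambda,\qquad E_1=\mathcal E_{\bar v}+\int\big(\tfrac12\operatorname{tr}R+\Lambda\big).$$
By (15) and (16), $E_1=-\kappa t+o(t)$. The function $e_1$ is $C^1$ for $t>0$. Using (9), (13), (14) and $|D_W\langle f\rangle|\le|D_Wf|+1$, we get
$$\|D_We_1\|_{L^1(\Omega)}\le Ct^{-3/4}.$$

Take $\zeta_1\in C_c^\infty(\Omega)$ equal to $1$ near $\overline{\Omega_3}$, and put
$$m_1=\zeta_1e_1W+(1-\zeta_1)(e_1+p_1)\bar v\ \in L^\infty_tL^1_x .$$
Outside $\overline{\Omega_3}$, $(\bar v,p_1)$ is a classical Euler solution with energy density $e_1$. Hence
$$g:=\partial_te_1+\operatorname{div}m_1=\zeta_1D_We_1+\big(e_1W-(e_1+p_1)\bar v\big)\cdot\nabla\zeta_1 .$$
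This function is continuous for $t>0$ and supported in $\Omega$. It satisfies $\|g\|_1\le Ct^{-3/4}$ and $\int g=E_1'$.

Every function that is $o(t)$ is strictly majorized, for small $t>0$, by a $C^1$ function that vanishes together with its derivative at $0$. We can therefore choose $E\in C^1([0,T])$ with $E(0)=0$, $E'(0)=-\kappa$, $E'<0$, and
$$b(t):=\frac{E(t)-E_1(t)}{|\Omega|}>d\,\|S'(t)\|_\infty\qquad\text{for }t>0 .$$
Set
$$\lambda=\tfrac2d(\Lambda+b\mathbf 1_\Omega)-\tfrac1d\operatorname{tr}(R_1-R),\qquad \bar R=R_1+\lambda\,\mathrm{Id},\qquad p=p_1-\lambda .$$
By (15), $\bar R>0$ in $\Omega$, up to the boundary. Outside $\Omega$, $\bar R=0$. The energy density is $\frac12|\bar v|^2+\frac12\operatorname{tr}\bar R=e_1+b\mathbf 1_\Omega$.

Let $D=-\kappa^{-1}E'\,\rho_t*\mu$. The function $g+b'\mathbf 1_\Omega+D$ has mean zero on $\Omega$ and $L^1$ norm at most $Ct^{-3/4}$. So
$$m=m_1-\mathcal B(g+b'\mathbf 1_\Omega+D)$$
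is continuous for $t>0$ and integrable on $(0,T)\times\mathbb R^d$. It satisfies $\partial_t(e_1+b\mathbf 1_\Omega)+\operatorname{div}m=-D$.

Proposition 5(ii) now gives infinitely many solutions satisfying (1), with $\mathcal E_v=E$ on $[0,T)$. Strong continuity at $t=0$ follows from (6).

If $d=2$, the field $v(T)=\bar v(T)$ is smooth, decays at infinity, and has compactly supported vorticity. Continue it by the global classical solution [MB]. By weak lower semicontinuity, the energy density can only jump downward at time $T$. The local energy inequality therefore persists. ∎

## 7. Proof of Theorem C

We may assume $\alpha<1/2$. Put $\beta=\alpha/5$, $q=d/\beta$ and $\Gamma^r=\{\operatorname{dist}(\cdot,\Gamma)<r\}$.

### Step 1. The layer

By Whitney extension, choose $\phi\in C^{1,\alpha}(\mathbb R^d)$ that is positive on the plus side of $\Gamma$ and negative on the other, with $\nabla\phi=\nu$ on $\Gamma$ and $|\phi|\simeq\min(1,\operatorname{dist}(\cdot,\Gamma))$. Extend $a$ and $j$ to bounded $C^\alpha$ fields.

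Now replace $\phi,a,j$ by their convolutions with $\rho_t$, and write $\nu=\nabla\phi$. Fix a profile $\psi$, with $\gamma$ as in Section 6. Fix also a smooth function $c>0$ that is constant outside a ball. Put
$$y=\phi/t,\qquad\xi=(y-a\cdot\nu)/c .$$
Where $y$ is bounded, the first derivatives of $a,j,\nu,c$ are $\mathcal O(t^{\alpha-1})$. In the same region, $\partial_t\phi$, $|\nu|^2-1$ and $j\cdot\nu$ are $\mathcal O(t^\alpha)$.

Let $\chi\in C_c^\infty(\mathbb R)$ equal $1$ on a sufficiently large interval, and define
$$V=\chi(y)\big(a+j\Psi(\xi)\big)+(1-\chi(y))v_0,$$
$$R=\gamma(\xi)(j-c\nu)\otimes(j-c\nu),\qquad\pi=-c^2\gamma(\xi).$$
On the strip $\{y\in\operatorname{supp}\chi\}$, interior estimates for the harmonic field $v_0$ give $V=a+j\Psi(\xi)+\mathcal O(t^\alpha)$. Hence, on this strip and up to errors $\mathcal O(t^\alpha)$,
$$t\nabla V=\frac{\psi(\xi)}c\,j\otimes\nu,\qquad t(\partial_tV+V\cdot\nabla V)=-\xi\psi(\xi)j,\qquad t(\operatorname{div}R+\nabla\pi)=\xi\psi(\xi)j .$$
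So $\operatorname{div}V$ and $F=\partial_tV+\operatorname{div}(V\otimes V+R)+\nabla\pi$ are $\mathcal O(t^{\alpha-1})$ on the strip. Off the strip, $\operatorname{div}V=0$ and $F=\frac12\nabla|v_0|^2$. Interior estimates and the decay of $v_0$ then give
$$\|F\|_\infty+t\|\nabla F\|_\infty+t^{-1/2}\|F\|_2\le Ct^{\alpha-1},\qquad\|\nabla_{t,x}V\|_2\le Ct^{-1/2}.$$

Let $g=\mathbb Q(V-v_0)=\nabla\Delta^{-1}\operatorname{div}V$. The strip meets any ball of radius $r$ in measure at most $Cr^{d-1}\min(r,t)$. Therefore
$$|g|+t|\nabla g|\le Ct^\alpha|\log t|\,(1+|x|)^{1-d},\qquad\|g\|_2^2=\int g\cdot(V-v_0)\le Ct^{1+\alpha}|\log t| .$$

Put $\ell=Lt$, with $L$ so large that the strip lies in $\Gamma^\ell$. Define
$$\|f\|_{(t)}=\ell^{-\beta}\|f\|_q+\ell^\beta[f]_{C^\beta}+\ell^{-1/2}\|f\|_2 .$$
This norm controls $\|f\|_\infty$, and $\mathbb P$ is bounded in it, both uniformly in $\ell$. For $s\le t$ we have $\|f\|_{(t)}\le(t/s)^\beta\|f\|_{(s)}$. For fixed $L$, the estimates above give
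$$\|F\|_{(t)}=O(t^{4\beta-1}),\qquad\|g\|_{(t)}=o(t^{2\beta}). \tag{17}$$

### Step 2. Moving a force toward the sheet

For small $\ell$, every bounded field $f$ supported in $\Gamma^{3\ell}$ can be decomposed linearly as
$$f=\mathcal N_tf+\operatorname{div}\mathcal S_tf .$$
Here $\mathcal N_tf$ is supported in $\overline{\Gamma^\ell}$, and $\mathcal S_tf$ is symmetric and supported in $\overline{\Gamma^{4\ell}}$. With $C$ independent of $\ell$,
$$\|\mathcal N_tf\|_{(t)}\le C\big(\ell^{-\beta}\|f\|_q+\ell^{-1/2}\|f\|_2\big),\qquad\|\mathcal S_tf\|_\infty+\ell^\beta[\mathcal S_tf]_{C^\beta}\le C\ell\|f\|_\infty. \tag{18}$$

To construct this decomposition, let $e_i$ be a basis of the rigid motions that is orthonormal in $L^2(\rho\,dx)$. On $B_4$ put $\Pi f=\rho\sum\langle f,e_i\rangle e_i$. Then $f-\Pi f$ is orthogonal to rigid motions, so Lemma 3 gives
$$f=\Pi f+\operatorname{div}\mathcal S(f-\Pi f).$$
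For each $z\in\Gamma$, rescale this identity to $B_{4\ell}(z)$ and apply it to $\vartheta_zf$, where
$$\vartheta_z(x)=\frac{\rho_{4\ell}(x-z)}{\int_\Gamma\rho_{4\ell}(x-z')\,d\mathcal H^{d-1}(z')}\le C\ell^{1-d}\qquad\text{on }\Gamma^{3\ell}.$$
Then integrate over $z\in\Gamma$.

The quantity $|\mathcal N_tf|+\ell|\nabla\mathcal N_tf|$ at $x$ is at most a constant times the average of $|f|$ on $B_{5\ell}(x)$. This gives the first bound in (18). The second follows from Lemma 3 and Morrey's inequality. The construction depends continuously on $\ell$.

### Step 3. An exact Reynolds pair

Let $\zeta=\zeta_0(\operatorname{dist}(x,\Gamma)/\ell)$, where $\zeta_0$ is smooth, equals $1$ on $[0,2]$ and vanishes on $[5/2,\infty)$. For a field $w$, put
$$S=V\odot w+\tfrac12w\odot w,\qquad f=S\nabla\zeta .$$
We solve
$$w(t)=-g(t)-\int_0^t\mathbb P\big(F-\mathcal N_sf\big)(s)\,ds \tag{19}$$
in the set of $w\in C((0,T];L^2)$ with $\|w(t)\|_{(t)}\le t^{2\beta}$.

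On this set, (18) shows that $w\mapsto\mathcal N_sf$ is Lipschitz in $\|\cdot\|_{(s)}$ with constant $C/(Ls)$, where $C$ does not depend on $L$. Moreover,
$$\int_0^t(t/s)^\beta\,\frac C{Ls}\,s^{2\beta}\,ds=\frac C{L\beta}\,t^{2\beta}.$$
Choose $L$ large and then, using (17), choose $T$ small. The right side of (19) is then a contraction of this set in the norm $\sup_tt^{-2\beta}\|w\|_{(t)}$.

The field $\bar v=V+w$ is divergence free. By (19), $w$ is divergence free and curl free outside $\overline{\Gamma^\ell}$. Hence $\operatorname{div}S=\operatorname{div}(\zeta S)-f$, and
$$\partial_t\bar v+\operatorname{div}(\bar v\otimes\bar v+R)\equiv\mathcal N_tf+\operatorname{div}S=\operatorname{div}(\zeta S-\mathcal S_tf).$$
Thus $\bar v$ and $R_1=R-\zeta S+\mathcal S_tf$ form a Reynolds pair. Both are bounded, and both are continuous for $t>0$. The stress $R_1$ is supported in $\overline{\Gamma^{4\ell}}$, and $|R_1-R|\le Ct^{2\beta}$.

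### Step 4. Energy

Apply Lemma 1 with $\Phi=V-g$. We have
$$\|\bar v-\Phi\|_2=o(\sqrt t),\qquad\|\nabla_{t,x}\Phi\|_2\le Ct^{-1/2},\qquad\|\nabla\Phi-\nabla V\|_\infty=o(1/t).$$
Consequently,
$$E_1:=\mathcal E_{\bar v}+\tfrac12\int\operatorname{tr}R_1=\tfrac12\int\operatorname{tr}R+\int_0^t\!\!\int R:\nabla V+o(t).$$
By the coarea formula, $E_1=-\kappa_1t+o(t)$, where
$$\kappa_1=\int_\Gamma\Big(c|j|^2\int\gamma\psi-\tfrac12c\,(|j|^2+c^2)\int\gamma\Big)\,d\mathcal H^{d-1}.$$
Let $c\to|j|$ uniformly on $\Gamma$ and choose $\psi$ as in (11). Then $\kappa_1\to\kappa$. We may therefore fix $c$ and $\psi$ at the outset so that $\kappa_1>\kappa'$.

Put $\Omega_t=\Gamma^{5\ell}$ and
$$\lambda(t)=\frac{2(-\kappa't-E_1(t))}{d\,|\Omega_t|},\qquad\bar R=R_1+\lambda\mathbf 1_{\Omega_t}\mathrm{Id}.$$
For small $t$, $\lambda$ lies between two positive constants. Hence $\bar R>0$ on $\Omega_t$. Proposition 5(i) gives infinitely many bounded solutions with $\mathcal E_v=-\kappa't$ for $t<T$. They are classical and irrotational outside $\overline{\Omega_t}$. Decreasing $T$ slightly includes the endpoint.

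### Step 5. Pressure

The pressure is $p=\mathcal R(\bar v\otimes\bar v+R_1)-\lambda\mathbf 1_{\Omega_t}$, where $\mathcal R=(-\Delta)^{-1}\operatorname{div}\operatorname{div}$.

Let $G$ be the domain bounded by $\Gamma$. Smooth even Calderón–Zygmund operators map the indicator of a bounded $C^{1,\alpha}$ domain into $L^\infty$ [MOV]. Write $v_0\otimes v_0=f_1+f_2\mathbf 1_G$, with $f_1\in C^\alpha\cap L^2$ and $f_2\in C^\alpha$. Freezing $f_2$ at the point of evaluation shows that $\mathcal R(v_0\otimes v_0)$ is bounded. So are its mollifications.

It remains to bound $\mathcal RX$, where $X=\bar v\otimes\bar v+R_1-\rho_t*(v_0\otimes v_0)$. We have
$$\|X\|_\infty+t^\beta[X]_{C^\beta}\le C,\qquad\|X\|_{L^q(\mathbb R^d\setminus\Omega_t)}\le Ct^\beta .$$
Split the singular integral at a point $x$ into three parts.

- The part over $B_t(x)$ is bounded by the Hölder estimate.
- The part over $\Omega_t\setminus B_t(x)$ is bounded by a dyadic sum, since $|\Omega_t\cap B_r(x)|\le Ctr^{d-1}$.
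- The remaining part is at most $Ct^{-d/q}t^\beta=C$, by Hölder's inequality.

Hence $p$ is bounded. ∎

For these solutions the energy flux $(\frac12|v|^2+p)v$ is integrable, and the dissipation distribution is supported in the closure of the turbulent zone. Its total mass up to time $t$ is therefore $\kappa't\ge0$. Thus they are admissible in the sense of [MS].
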